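\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem*{theoremnonumber}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bfx}{\mathbf{x}}
\newcommand{\bfn}{\mathbf{n}}
\newcommand{\bfu}{\mathbf{u}}
\newcommand{\bfalpha}{\boldsymbol{\alpha}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\Po}{Po}
\DeclareMathOperator{\lcm}{lcm}

\title{On the Odd Moments of Reduced Residues and a Cumulant Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Montgomery and Vaughan predicted that the odd central moments of the number of
integers coprime to $q$ in a random interval of length $h$ have at most the
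order of the corresponding Poisson moments. Bloom and Kuperberg proved this up
to a power of $\log h$. Here the conjecture is proved in full, uniformly in $q$
and $h$, and the range in which all central moments are asymptotically
Poissonian is determined. The proof uses the partition operator with which
Heuberger and Kropf removed logarithms from a multidimensional Berry--Esseen
estimate.
\end{abstract}

\section{Introduction}

Sets of integers produced by a sieve often resemble random sets, and the reduced
residues modulo $q$ are the basic example. Let $P=\phi(q)/q$, choose $n$
uniformly modulo $q$, and let $N$ count the integers among $n+1,\dots,n+h$ which
are coprime to $q$. The mean of $N$ is $\lambda=Ph$. If the $h$ events were
independent, the $k$th central moment would be
$O(\lambda+\lambda^{\lfloor k/2\rfloor})$. For even $k$, this bound holds for
every modulus by the following theorem, which was the key to a problem of
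Erd\H{o}s on gaps between reduced residues.

\begin{theoremnonumber}[Montgomery and Vaughan~\cite{MV}]
Let $k\ge2$ be fixed. Uniformly in $q$ and $h$,
\[
  M_k(q,h):=q\,\E(N-\lambda)^k\ll q(\lambda+\lambda^{k/2}).
\]
\end{theoremnonumber}

For odd $k$, Montgomery and Vaughan lowered the exponent by $1/(7k)$ at the cost
of a power of $1/P$, and they suggested that the true exponent is $(k-1)/2$.
Following \cite{BK,K}, we understand their conjecture as the bound
\begin{equation}\label{eq:conjecture}
  M_k(q,h)\ll q(\lambda+\lambda^{(k-1)/2})\qquad(k\ge3\text{ odd}).
\end{equation}
Montgomery and Soundararajan~\cite{MS} developed the method of \cite{MV} in
their work on primes in short intervals. For the moduli arising there,
Kuperberg~\cite{K} obtained the right power of $h$ when $k=3$, and de la
Bret\`eche~\cite{dlB} evaluated the related sum of ternary singular series. The
best previous general result is due to Bloom and
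Kuperberg~\cite[Theorem~1]{BK}. They proved \eqref{eq:conjecture} with an
additional factor $(\log h)^{O_k(1)}$. They also raised the problem of finding
an asymptotic formula for odd $k$, and pointed to a proposal of
Gorodetsky~\cite{G} to model these moments by those of a centred Poisson
variable.

In this article we prove \eqref{eq:conjecture} and determine when the Poisson
model describes all moments. The result is Theorem~\ref{th:moments} below. It
follows from a cumulant inequality, Theorem~\ref{th:cumulants}, which is the
subject of Section~\ref{sec:cumulants}. Section~\ref{sec:examples} contains two
examples, and Section~\ref{sec:proofs} contains the proofs.

Throughout, $q$ and $h$ are positive integers, $p$ is a prime,
$e(u)=e^{2\pi iu}$, and $\|u\|$ is the distance from $u$ to $\Z$. A statement in
square brackets has value $1$ if it is true and $0$ otherwise. In ranges of
summation, $x\sim X$ means $X\le x<2X$. Implied constants depend only on $k$ and
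$\varepsilon$. The law of $N$ depends only on the set of primes dividing $q$, so
we assume that $q$ is squarefree.

\begin{theorem}\label{th:moments}
Let $k\ge2$, let $\Po_k(\lambda)$ be the $k$th central moment of the Poisson
distribution with mean $\lambda$, and put
\[
  \rho=\prod_{p\mid q,\ p>h}\Bigl(1-\frac1p\Bigr).
\]
Then, uniformly in $q$ and $h$,
\begin{equation}\label{eq:main}
  M_k(q,h)=q\Po_k(\lambda)\bigl(1+O(\rho)\bigr).
\end{equation}
In particular, \eqref{eq:conjecture} holds for every odd $k\ge3$.
\end{theorem}

The coefficient of $\lambda^j$ in $\Po_k(\lambda)$ counts the partitions of
$\{1,\dots,k\}$ into $j$ parts, none of which is a singleton. Hence
$\Po_k(\lambda)\asymp\lambda+\lambda^{\lfloor k/2\rfloor}$, and the last
assertion follows from $\rho\le1$.

The starting point of the proof is an idea of Heuberger and Kropf~\cite{HK}.
They avoid a logarithmic loss in the multidimensional quasi-power theorem by
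correcting the characteristic function with a non-linear operator, built from
the M\"obius function of the partition lattice, instead of a linear one. In our
setting, the same operator isolates sums which can be bounded with a power of
$h$ to spare for all $k\ge4$. For $k=3$ there is nothing to spare, and we need
cancellation. The difficulty there, compared with \cite{dlB}, is that the
variables run over the divisors of an arbitrary $q$, which need not be well
distributed in arithmetic progressions.

Finally, we record that the error term in \eqref{eq:main} has the right order
for $k=2$.

\begin{proposition}\label{prop:variance}
Uniformly in $q$ and $h$, we have $\lambda-M_2(q,h)/q\asymp\rho\lambda$.
Consequently, along a sequence of pairs $(q,h)$, the quotient
$M_k(q,h)/(q\Po_k(\lambda))$ tends to $1$ for all $k\ge2$ if and only if
$\rho\to0$.
\end{proposition}

\section{A Cumulant Inequality}\label{sec:cumulants}

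Let $L=\{1,\dots,k\}$ and let $\Pi_L$ be its lattice of partitions. For a vector
$\bfalpha=(\alpha_j)_{j\in L}$ and $J\subseteq L$, let $\bfalpha^J$ be the
vector obtained by setting the coordinates outside $J$ to zero.

\begin{definition}[Heuberger and Kropf~\cite{HK}]
For a function $\varphi$ of $k$ variables, put
\[
  \Lambda(\varphi)(\bfalpha)=\sum_{\pi\in\Pi_L}\mu_\pi
  \prod_{J\in\pi}\varphi(\bfalpha^J),\qquad
  \mu_\pi=(-1)^{|\pi|-1}(|\pi|-1)!\,.
\]
\end{definition}

If $\varphi$ is a characteristic function, then $\Lambda(\varphi)$ is a joint
cumulant of characters. The corresponding operation on measures appears in work
of Streitberg~\cite{Str}.

The cumulants $\kappa_k$ and the factorial cumulants $\kappa_{[k]}$ of $N$ are
defined by
\[
  \log\E e^{zN}=\sum_{k\ge1}\kappa_k\frac{z^k}{k!},\qquad
  \log\E(1+z)^N=\sum_{k\ge1}\kappa_{[k]}\frac{z^k}{k!}.
\]
Thus $\kappa_{[1]}=\lambda$, and in terms of Stirling numbers of the second
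kind,
\begin{equation}\label{eq:stirling}
  \kappa_k=\sum_{j=1}^k\genfrac{\{}{\}}{0pt}{}{k}{j}\kappa_{[j]}.
\end{equation}
For a Poisson variable, all factorial cumulants after the first vanish. Our
second main result bounds them for $N$.

\begin{theorem}\label{th:cumulants}
Uniformly in $q$ and $h$, we have
\[
  \kappa_{[2]}\ll\rho\lambda,\qquad
  \kappa_{[3]}\ll\rho^2\lambda,\qquad
  \kappa_{[k]}\ll P^kh^{k/3+\varepsilon}\quad(k\ge4,\ \varepsilon>0).
\]
\end{theorem}

We do not claim that the exponent $k/3$ is optimal. What matters for
Theorem~\ref{th:moments} is that $k/3<\lfloor k/2\rfloor$ for $k\ge4$. By
\eqref{eq:stirling} and the method of moments, we also obtain a central limit
theorem.

\begin{corollary}
For $\lambda\ge1$, we have $\kappa_3\ll\lambda$ and
$\kappa_k\ll\lambda^{k/3+\varepsilon}$ for $k\ge4$. Hence $N$ is asymptotically
normal along any sequence of pairs $(q,h)$ with $\lambda\to\infty$ and
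$\kappa_2\ge\lambda^{2/3+\delta}$ for some fixed $\delta>0$.
\end{corollary}

We close this section by explaining the role of $\Lambda$. Fourier expansion
writes the $k$th moment of $N$ as a sum over tuples of fractions with
$\alpha_1+\dots+\alpha_k\in\Z$. Subtracting the mean is a linear correction, and
it removes only the tuples with a zero coordinate. Tuples consisting of one
triple and several pairs, each with sum zero, survive. Their contribution can
have the full size of \eqref{eq:conjecture}, so every logarithm lost in counting
is lost in the result.

The operator $\Lambda$ also removes the tuples which split into unrelated
groups (Lemma~\ref{le:vanishing}). In each remaining tuple, the denominators of
any one or two fractions near zero share a large factor with the other
denominators. We count these tuples one fraction at a time, using relative
greatest common divisors and the spacing of fractions as Bloom and
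Kuperberg~\cite{BK} do. The shared factors allow an order of counting which
costs only $h^{k/3}$.

\section{Examples of Moment Asymptotics}\label{sec:examples}

We apply Theorem~\ref{th:moments} in two situations. Both use only Mertens'
estimate for $\prod_{p\le y}(1-1/p)$.

\subsection{Integers Without Small Prime Factors}
Let $q$ be the product of the primes up to $h^u$, where $h\ge2$ and $u\ge1$.
Then $\rho\asymp1/u$, and so
\[
  M_k(q,h)=q\Po_k(\lambda)\bigl(1+O(1/u)\bigr).
\]
For odd $k\ge3$ and fixed $u$, this gives $M_k(q,h)\ll q(h/\log h)^{(k-1)/2}$
as $h\to\infty$. Kuperberg~\cite{K} predicted that this is the exact order. The
matching lower bound follows as soon as $u$ exceeds a constant depending on $k$.

\subsection{Between the Poisson and the Normal Distribution}
For every modulus, $\rho\ll P\log 2h$. Thus all central moments are
asymptotically Poissonian whenever $\log 2h=o(q/\phi(q))$. For bounded
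$\lambda$, this is the regime studied by Hooley~\cite{H}. If instead
$\lambda\to\infty$, then $N$ is asymptotically normal, and for odd $k\ge3$ we
obtain the exact speed at which the standardised moment tends to zero:
\[
  \E\Bigl(\frac{N-\lambda}{\sqrt\lambda}\Bigr)^k
  =\binom k3(k-4)!!\,\frac{1+o(1)}{\sqrt\lambda},
\]
where $(-1)!!=1$.

\section{Proofs}\label{sec:proofs}

We first treat cumulants of arbitrary order, then the third cumulant, and
finally deduce the results stated above.

\subsection{An Ordering Lemma}

The following proof uses random orderings, as is done for threshold processes on
graphs in \cite{ABW}. We say that $I$ \emph{crosses} $J$ if it meets both $J$
and $L\setminus J$.

\begin{lemma}\label{le:order}
Let $k\ge3$. Suppose that numbers $\ell_j\ge0$ for $j\in L$ and $x_I\ge0$ for
$I\subseteq L$, $|I|\ge2$, satisfy
\begin{equation}\label{eq:cut}
  \sum_{j\in J}\ell_j+\sum_{I\text{ crosses }J}x_I\ge1
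  \qquad(1\le|J|\le2).
\end{equation}
For $S\subseteq L$ and $j\in L\setminus S$, put
\begin{equation}\label{eq:cost}
  c(j,S)=\Bigl(1-\ell_j-\sum_{I\ni j}x_I
  \bigl([I\cap S\ne\emptyset]+[I\subseteq S\cup\{j\}]\bigr)\Bigr)^+ .
\end{equation}
Define the cost of a sequence $j_1,\dots,j_n$ of distinct elements to be
$\sum_i c(j_i,\{j_1,\dots,j_{i-1}\})$. Then some ordering of $L$ has cost at
most $k/3$.
\end{lemma}

\begin{proof}
Note that $c(j,S)\le1$ and that $c(j,S)$ does not increase when $S$ grows.
Choose a longest sequence, possibly empty, whose cost is at most a third of its
length. Let $S$ be its set of elements, and suppose that $S\ne L$.

Call a pair $(i,j)$ of distinct elements of $L\setminus S$ a \emph{link} if
$c(j,S\cup\{i\})=0$. Choose a maximal family of disjoint links. These links and
the remaining singletons of $L\setminus S$ are called \emph{blocks}. If $\{j\}$
and $B$ are different blocks, then
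\begin{equation}\label{eq:positive}
  c(j,S\cup B)>0.
\end{equation}
For a singleton $B$, this follows from the maximality of the family. For a link
$B$, we could otherwise append $B$ and $j$ to the sequence at cost at most $1$.

Give the blocks independent uniform times in $[0,1]$ and append them in the
order of these times. We show that a singleton has expected cost at most $1/3$,
and a suitably ordered link at most $1/2$. Some ordering of $L$ then has cost at
most $k/3$, contradicting the choice of $S$.

The quantity subtracted from $1$ in \eqref{eq:cost} is a sum of terms, each a
weight $\ell_j$ or $x_I$ times a multiplier. Call a term \emph{safe} if its
weight is $\ell_j$ or if $I$ meets $S$. We replace the multipliers of safe terms
by $1$, which can only increase the cost.

\emph{Singletons.} Let $\{j\}$ be a block. For a term which is not safe, $I$
meets $t\ge1$ other blocks. Call the term \emph{narrow} if $t=1$ and \emph{wide}
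otherwise. Given that $j$ has time $u$, its multiplier is $0$ with probability
$(1-u)^t$, is $2$ with probability $u^t$, and is $1$ otherwise.

By \eqref{eq:cut}, we may lower the weights until their sum is $1$. This
preserves \eqref{eq:positive}. By convexity, it suffices to split the weights
into portions whose average multipliers $\gamma$ satisfy
$\E(1-\gamma)^+\le1/3$. A safe term alone gives $0$, and a wide term alone gives
$1/(t+1)\le1/3$. Now combine equal weights of a narrow term with block $B$ and
of a term which is not safe and does not meet $B$. This portion gives
\[
  \int_0^1(1-u)\,\frac{1+(1-u)^t-u^t}{2}\,du
  =\frac14+\frac{t}{2(t+1)(t+2)}\le\frac13 .
\]
It remains to use up all narrow weight in such portions. If no block carries
more than half of it, arrange it block by block on a circle and pair opposite
points. Otherwise, let $B$ carry the largest narrow weight $y$. Let $z$ be the
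total weight of the safe terms and of the wide terms meeting $B$. By
\eqref{eq:positive}, $2y+z<1$, so all remaining terms have total weight
$1-y-z>y$. We can therefore pair $y$ first with all other narrow weight and then
with wide terms not meeting $B$.

\emph{Links.} Let $(i,j)$ be a block. Put
\[
  m=x_{\{i,j\}},\qquad s=\sum_{I\supsetneq\{i,j\}}x_I,\qquad
  a_i=\ell_i+\frac s2+\sum_{I\ni i,\ I\not\ni j}x_I,
\]
and define $a_j$ symmetrically. If $i$ comes first, the quantity $G$ subtracted
for $i$ satisfies $0\le G\le2a_i$ and $\E G\ge a_i$. If $a_i\ge1/2$, then
$(1-G)^+\le1-G/(2a_i)$ has mean at most $1/2$, and $j$ costs nothing.

If $a_i<1/2$, then \eqref{eq:cut} for $\{i,j\}$ gives $a_j>1/2$, and
\eqref{eq:cut} for $\{i\}$ gives $2m+s>1$. In this case we place $j$ first. Its
expected cost is at most $1/2$, and $i$ costs nothing.
\end{proof}

\subsection{Cumulants of Arbitrary Order}

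For $\alpha\in q^{-1}\Z/\Z$ with reduced denominator $r$, put
$H(\alpha)=\min(h,\|\alpha\|^{-1})$. Expanding the coprimality condition into
Ramanujan sums gives
\[
  N-\lambda=\sum_{\alpha\ne0}b(\alpha)e(n\alpha),\qquad
  b(\alpha)=P\frac{\mu(r)}{\phi(r)}\sum_{d=1}^he(d\alpha).
\]
As $P\le\phi(r)/r$, we have $|b(\alpha)|\le H(\alpha)/r$. Write
$\alpha(J)=\sum_{j\in J}\alpha_j$, and let $\varphi(\bfalpha)=[\alpha(L)=0]$ be
the characteristic function of the vector $(n,\dots,n)$. Joint cumulants are
multilinear, so for $k\ge2$,
\begin{equation}\label{eq:fourier}
  \kappa_k=\sum_{\alpha_1,\dots,\alpha_k\ne0}
  b(\alpha_1)\cdots b(\alpha_k)\,\Lambda(\varphi)(\bfalpha).
\end{equation}

\begin{lemma}\label{le:vanishing}
If $\Lambda(\varphi)(\bfalpha)\ne0$, then $\alpha(L)=0$, and for every
$\emptyset\ne J\subsetneq L$ there is a set $B\subseteq L$ with
$\alpha(B\cap J)=-\alpha(B\setminus J)\ne0$.
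\end{lemma}

\begin{proof}
The first assertion is clear. If no such $B$ exists, then
$\varphi(\bfalpha^B)=\varphi(\bfalpha^{B\cap J})\varphi(\bfalpha^{B\setminus J})$
for all $B$. The product belonging to $\pi$ in $\Lambda(\varphi)(\bfalpha)$ then
depends only on the common refinement $\pi'=\pi\wedge\{J,L\setminus J\}$.

As in \cite{HK}, we use Weisner's theorem \cite[Corollary~3.9.3]{Sta}: in a
finite lattice, $\sum_{t\wedge a=\hat0}\mu(t,\hat1)=0$ whenever $a\ne\hat1$.
Apply it to the interval above $\pi'$. Since $\mu_\pi=\mu(\pi,\{L\})$, the
coefficients belonging to each $\pi'$ sum to zero, and so
$\Lambda(\varphi)(\bfalpha)=0$.
\end{proof}

\begin{proposition}\label{prop:higher}
For $k\ge3$, we have $\kappa_k\ll h^{k/3+\varepsilon}P^{-k2^k}$.
\end{proposition}

\begin{proof}
We may assume that $h\ge2$. Consider a tuple contributing to
\eqref{eq:fourier}, with denominators $r_j$, and put $H_j=H(\alpha_j)$. Let
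$g_I$ be the product of the primes which divide $r_j$ exactly for $j\in I$. As
$\alpha(L)=0$, no prime divides exactly one $r_j$, so only sets with $|I|\ge2$
occur.

Let $1\le|J|\le2$ and take $B$ from Lemma~\ref{le:vanishing}. The denominator of
$\alpha(B\cap J)$ divides the product of those $g_I$ for which $I$ crosses $J$.
Hence
\[
  \prod_{I\text{ crosses }J}g_I\ge\|\alpha(B\cap J)\|^{-1}
  \ge\frac12\min_{j\in J}H_j .
\]
Thus \eqref{eq:cut} holds for the numbers defined by $g_I=h^{x_I}$ and
$H_j/2=h^{1-\ell_j}$. Relabel the indices so that the ordering provided by
Lemma~\ref{le:order} is $k,k-1,\dots,1$. Factor $r_j=v_jm_ju_j$, where
\[
  v_j=\prod_{\min I=j}g_I,\qquad
  m_j=\prod_{\substack{I\ni j\\ \min I<j<\max I}}g_I,\qquad
  u_j=\prod_{\max I=j}g_I .
\]
The lemma says that $\prod_j\max(1,H_j/(2v_j^2m_j))\le h^{k/3}$. Moreover,
$\prod_ju_j=\prod_jv_j$, so $\prod_jr_j=\prod_jv_j^2m_j$. Since there are only
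$k!$ relabellings and $\Lambda(\varphi)\ll1$, we obtain
\begin{equation}\label{eq:sequential}
  \kappa_k\ll h^{k/3}\sum_{\substack{\alpha_1,\dots,\alpha_k\ne0\\ \alpha(L)=0}}
  \ \prod_{j=1}^k\min\Bigl(1,\frac{H_j}{v_j^2m_j}\Bigr).
\end{equation}

We evaluate this sum in $k$ steps. In step $j$, we choose $\alpha_j$ and the
$g_I$ with $\min I=j$, admitting only choices which extend to a full tuple. The
earlier steps determine $m=m_j$ and $u_j$. Given $\alpha_j$, the number $v=v_j$
is known, and there are at most $2^{k\omega(v)}$ choices for the $g_I$.

The denominator of $\alpha_1+\dots+\alpha_j=-\sum_{i>j}\alpha_i$ is coprime to
$u_j$. Therefore two admissible values of $\alpha_j$, belonging to $v$ and $v'$,
differ by a fraction whose denominator divides $m\lcm(v,v')$.

Restrict to one of $O(\log h)$ ranges $H_j\sim H$ with $H\le h$, so that
$\|\alpha_j\|\le1/H$. For each $v>h$, there are $O(mv/H)$ admissible values.
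Their total contribution to step $j$ is
\[
  \ll\sum_{v\mid q}\frac{2^{k\omega(v)}}{v}\le P^{-2^k}.
\]
For $v\le h$, we have $2^{k\omega(v)}\ll h^\varepsilon$, and a whole range
$v\sim V$ contains $O(1+mV^2/H)$ admissible values. Because of the minimum in
\eqref{eq:sequential}, this range contributes $O(h^\varepsilon)$. So each step
contributes a factor $O(h^{2\varepsilon}P^{-2^k})$, uniformly in the earlier
choices. Renaming $\varepsilon$ completes the proof.
\end{proof}

\subsection{A Trilinear Estimate}

Let $s(u)=\sin(\pi u)/(\pi u)$ and $K(\bfu)=s(u_1)s(u_2)s(u_3)$. For a triple
$\bfx=(x,y,z)$ of positive integers, let $\mathcal L(\bfx)$ be the set of
triples $\bfn$ of non-zero integers with
\[
  n_1+n_2+n_3=0,\qquad x\mid n_1,\quad y\mid n_2,\quad z\mid n_3 .
\]
For $U>0$, define the absolutely convergent sums
\[
  T(\bfx;U)=\frac1{U^2}\sum_{\bfn\in\mathcal L(\bfx)}K(\bfn/U),\qquad
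  T_0(\bfx;U)=\frac1{Uxy}\sum_{n\ne0,\ z\mid n}s(n/U)^2 .
\]
Finally, let $w(n)=\prod_{p\mid n,\,p>3}(1-3/p)^{-1}$. The next lemma shows that
$T_0$ approximates $T$ on average when $z$ is the largest variable.

\begin{lemma}\label{le:trilinear}
Let $H>0$, and let $\beta_1,\beta_2,\beta_3$ be supported on the divisors of $q$
with $|\beta_i|\le w$. For powers of two $1\le X\le Y\le Z$, put
\[
  E(X,Y,Z)=\sum\beta_1(x)\beta_2(y)\beta_3(z)\,(T-T_0)(\bfx;xyz/H),
\]
the sum being over pairwise coprime $x\sim X$, $y\sim Y$, $z\sim Z$. Then
\[
  \sum_{X\le Y\le Z}|E(X,Y,Z)|\ll P^{-1}.
\]
\end{lemma}

\begin{proof}
Fix $\eta=10^{-4}$, and put $\sigma(n)=\sum_{d\mid n}d^{-\eta}$ and
$W=w^2\sigma$. The functions $w$, $\sigma$ and $W$ are submultiplicative, are
$O(n^\varepsilon)$, and have bounded averages. Since $W(p)=1+O(p^{-\eta})$, the
numbers
\[
  \delta_X=\sum_{x\sim X,\ x\mid q}\frac{W(x)}x
  \qquad\text{satisfy}\qquad \delta_X\ll1,\quad\sum_X\delta_X\ll P^{-1}.
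\]
Fix $X,Y,Z$, write $E=E(X,Y,Z)$, and restrict the $\beta_i$ to the three ranges.
Put
\[
  U_0=XYZ/H,\qquad A=U_0/Y,\qquad A'=U_0/Z\le A.
\]
All values $U$ and $U'$ below lie in $[U_0,8U_0]$.

\emph{Step 1: absolute values.} Let $\br u=1+|u|$ and
\[
  T^*(\bfx)=\frac1{U_0^2}\sum_{\bfn\in\mathcal L(\bfx)}
  \br{n_1/U_0}^{-5/4}\br{n_2/U_0}^{-5/8}\br{n_3/U_0}^{-5/8}.
\]
Both $s(u)$ and $s'(u)$ are $O(\br u^{-1})$. Hence
$s(tu)-s(u)\ll|t-1|^{1/8}\br u^{-7/8}$ for $t\asymp1$. If $u_1+u_2+u_3=0$, then
each $\br{u_i}$ is at most $\br{u_2}\br{u_3}$. It follows that
\begin{equation}\label{eq:holder}
  T(\bfx;U)\ll T^*(\bfx),\qquad
  T(\bfx;U)-T(\bfx;U')\ll|U/U'-1|^{1/8}\,T^*(\bfx).
\end{equation}

Let $f_i(n)=\sum_{d\mid n}|\beta_i(d)|$ and let $D\ge1$ be an integer. Summing
over the multiples of $\lcm(x,D)$ gives
\begin{equation}\label{eq:l1}
  \sum_{n\ne0,\ D\mid n}\frac{f_1(n)}{\br{n/U_0}^{5/4}}
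  \ll\frac{U_0}D\sum_x\frac{|\beta_1(x)|\,(x,D)}x .
\end{equation}
The number of divisors $y\sim Y$ of $n$ is at most
$(|n|/Y)^\eta\sigma(|n|)\le A^\eta\br{n/U_0}^\eta\sigma(|n|)$, as one sees by
passing to complementary divisors. Apply the Cauchy--Schwarz inequality to
$f_2(n)$, write $|n|=al$ with $l=\lcm(y,D)$, and use
\[
  \sum_{a\ge1}\sigma(a)\br{al/U_0}^{-9/8}\ll\frac{U_0}l\min(1,U_0/l)^{1/8}.
\]
This yields
\begin{equation}\label{eq:l2}
  \sum_{n\ne0,\ D\mid n}\frac{f_2(n)^2}{\br{n/U_0}^{5/4}}
  \ll U_0A^\eta\min(1,A)^{1/8}\,\frac{\sigma(D)}D
  \sum_{y\sim Y,\ y\mid q}\frac{W(y)\,(y,D)}y .
\end{equation}
The same bound holds for $f_3$ with $Z$ and $A'$ in place of $Y$ and $A$. The
sums over $x$ and $y$ on the right of \eqref{eq:l1} and \eqref{eq:l2} are
$\ll\sum_{d\mid D}W(d)\ll D^\varepsilon$.

Let $D(\bfx)$ be the product of the primes dividing at least two of $x,y,z$. It
divides every coordinate of every $\bfn\in\mathcal L(\bfx)$. Fixing $n_1$ and
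applying the Cauchy--Schwarz inequality to the sum over $n_2$, we get
\begin{equation}\label{eq:common}
  \sum_{D(\bfx)=D}|\beta_1(x)\beta_2(y)\beta_3(z)|\,T^*(\bfx)
  \ll A^\eta D^{-7/4}.
\end{equation}
For $D=1$, we keep all factors in \eqref{eq:l1} and \eqref{eq:l2}. Since also
$T_0\ll\min(1,A')/(xyz)$, this gives
\begin{equation}\label{eq:first}
  E\ll\Bigl(\sum_x\frac{|\beta_1(x)|}x\Bigr)
  (\delta_Y\delta_Z)^{1/2}(1+A)^\eta\min(1,A')^{1/16}.
\end{equation}

In the next two steps, we prove that
\begin{equation}\label{eq:second}
  E\ll A^{-1/600}\qquad(A\ge1).
\end{equation}
By \eqref{eq:first}, we may assume that $A$ is large. Put $R=A^{1/4}$ and
$\Delta=R^{1/16}$.

\emph{Step 2: separating the variables.} By \eqref{eq:first}, the $x$ with
$w(x)>R^{1/2}$ contribute $O(A^\eta R^{-1/2})$. We discard them, so that
$|\beta_1|\le R^{1/2}$. With the Ramanujan sums $c_r(n)$, put
\[
  T_1(\bfx;U)=\frac1{Uxy}\sum_{n\ne0,\ z\mid n}s(n/U)^2
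  \sum_{r\mid(x,y),\ r\le R}c_r(n).
\]
This equals $T_0$ when $(x,y)=1$, so we may replace $T_0$ by $T_1$ in $E$.

Let $\tau$ be the divisor function. For $r\mid(x,y)$, we have
$|c_r(az)|\le(r,a)(x,y,z)$ and
$\sum_{a\ge1}(r,a)\br{az/U_0}^{-15/8}\ll\tau(r)U_0/z$. Therefore
\eqref{eq:holder} holds for $T_1$ with the majorant
\[
  T_1^*(\bfx)=\frac{\tau(D(\bfx))^2\,(x,y,z)}{xyz}.
\]
This majorant also satisfies \eqref{eq:common}. Indeed, there are
$4^{\omega(D)}$ ways to specify which of $x,y,z$ each prime of $D$ divides, and
each way contributes $O(\tau(D)^2w(D)^3D^{-2})$.

We now make two changes in $E$. First, we replace $[(x,y)=1]$ by
$\sum_{d\mid(x,y),\,d\le\Delta}\mu(d)$, and likewise for the other two pairs.
The product of these three sums is $O(D(\bfx)^{1/8})$, and it equals the
original indicator if $D(\bfx)\le\Delta$. Second, we cut each of the three
ranges into $\lceil\Delta\rceil$ equal intervals. In each of the resulting
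boxes, we replace $xyz/H$ by its value $U$ at a corner. By \eqref{eq:holder} and
\eqref{eq:common}, applied to both $T$ and $T_1$, the total error is
\[
  \ll\Delta^{-1/8}A^\eta\sum_{D\ge1}D^{1/4-7/4}\ll\Delta^{-1/8}A^\eta .
\]
There remain $O(\Delta^6)$ sums of the form
\begin{equation}\label{eq:separated}
  \sum_{x,y,z}\beta_1(x)\beta_2(y)\beta_3(z)\,(T-T_1)(\bfx;U).
\end{equation}
Here $U$ is fixed, there is no coprimality condition, and the $\beta_i$ are
restrictions of the previous coefficients.

\emph{Step 3: the circle method.} In $L^2[0,1]$, we have
\[
  \Phi_x(\theta):=\frac Ux\,\#\Bigl\{a\in\Z:\Bigl|\theta-\frac ax\Bigr|
  <\frac1{2U}\Bigr\}-1=\sum_{n\ne0,\ x\mid n}s(n/U)e(n\theta),
\]
and thus $T(\bfx;U)=U^{-2}\int_0^1\Phi_x\Phi_y\Phi_z$. Write
$\Phi_x=\Phi_x'+\Phi_x''$, where $\Phi_x'$ is the contribution of the fractions
$a/x$ with reduced denominator at most $R$. The constant $-1$ belongs to
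$\Phi_x''$.

A fraction with reduced denominator $r$ has total weight $O(R^{1/2}U/r)$ in
$\sum_x\beta_1(x)\Phi_x$. An interval of length $1/U$ contains $O(1+V^2/U)$
reduced fractions with $r\sim V$. Summing over the dyadic ranges between $R$ and
$2X$ and using $X\le Y\le U/A$, we find that
\[
  \sum_x\beta_1(x)\Phi_x''(\theta)\ll R^{1/2}(U/R+X)\ll UR^{-1/2}
\]
for all $\theta$. By Parseval's identity and \eqref{eq:l2}, both
$\sum_y\beta_2(y)\Phi_y$ and $\sum_z\beta_3(z)\Phi_z$ have mean square
$O(UA^\eta)$. Hence $\Phi_x''$ contributes $O(A^\eta R^{-1/2})$ to
\eqref{eq:separated}.

Now let $a/r$ be reduced with $r\le R$. Every multiple of $1/y$ other than $a/r$
has distance at least $1/(ry)\ge1/U$ from $a/r$. So on the arc
$|\theta-a/r|<1/(2U)$, the function $\Phi_y$ is constant, with value
$[r\mid y]\,U/y-1$. The integral of $\Phi_z$ over this arc is
$U^{-1}\sum_{n\ne0,\,z\mid n}s(n/U)^2e(na/r)$. Therefore
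\begin{align*}
  \frac1{U^2}\int_0^1\Phi_x'\Phi_y\Phi_z
  &=\frac1{U^2x}\sum_{r\mid x,\ r\le R}\Bigl([r\mid y]\frac Uy-1\Bigr)
  \sum_{n\ne0,\ z\mid n}s(n/U)^2c_r(n)\\
  &=T_1(\bfx;U)+O\Bigl(\frac{R^2}{Uxz}\Bigr).
\end{align*}
These errors contribute $O(R^2Y/U)=O(R^{-2})$ to \eqref{eq:separated}.
Altogether,
\[
  E\ll A^\eta(\Delta^{-1/8}+\Delta^6R^{-1/2})\ll A^{\eta-1/512},
\]
which proves \eqref{eq:second}.

\emph{Step 4: summation.} For $A\ge1$, take the geometric mean of
\eqref{eq:first} and \eqref{eq:second}. For $A<1$, use \eqref{eq:first} alone.
In both cases,
\[
  E\ll\delta_X^{1/2}\delta_Y^{1/4}\delta_Z^{1/4}\,
  (1+A)^{-1/2000}\min(1,A')^{1/32}.
\]
If $A=XZ/H$ and $A'=XY/H$ are fixed, then each of $X,Y,Z$ determines the other
two. By H\"older's inequality, the product of the three $\delta$-factors then
has sum $O(P^{-1})$. The remaining factor has a bounded sum over all $A'\le A$
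in $\{2^j/H:j\in\Z\}$.
\end{proof}

\subsection{The Third Cumulant}

Let $t$ be uniform in $[0,q)$. Then $N$ has the same law as the number of
integers $m$ coprime to $q$ with $|m-t|<h/2$. In this model,
$N-\lambda=\sum_{r\mid q}\mu(r)\Psi_r(t)$, where
\[
  \Psi_r(t)=\#\{m\in r\Z:|m-t|<h/2\}-\frac hr
  =\frac hr\sum_{\alpha\in r^{-1}\Z\setminus\{0\}}s(h\alpha)e(\alpha t).
\]
The series converges in $L^3$. So the mean of a product of two or three
functions $\Psi_{r_i}$ is a sum over frequencies adding up to zero. If a prime
$p$ divides only one $r_i$, it cannot occur in the reduced denominator of the
corresponding frequency. Removing $p$ from $r_i$ then multiplies the mean by
$p$.

Put $B(u)=\{u\}(1-\{u\})=\sum_{a\ne0}u^2s(au)^2$, where $\{u\}$ is the
fractional part. For two factors, we recover the formula and the bound of
Hausman and Shapiro~\cite{HS}:
\begin{equation}\label{eq:variance}
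  \kappa_2=\sum_{r\mid q}B(h/r)\prod_{p\mid q/r}\Bigl(1-\frac2p\Bigr)
  \le\sum_{r\mid q}\frac hr\prod_{p\mid q/r}\Bigl(1-\frac2p\Bigr)=\lambda .
\end{equation}
For three factors, after removing these primes we write
$(r_1,r_2,r_3)=(gyz,gxz,gxy)$, as in \cite{K}. The frequencies are $n_i/(gxyz)$
with $\bfn\in\mathcal L(\bfx)$. With $\vartheta(n)=\prod_{p\mid n}(1-3/p)$, we
obtain
\begin{equation}\label{eq:third}
  \kappa_3=\sum_{gxyz\mid q}\mu(g)\,\vartheta\Bigl(\frac q{gxyz}\Bigr)\,
  \frac hg\,T\Bigl(\bfx;\frac{gxyz}h\Bigr).
\end{equation}

\begin{proposition}\label{prop:third}
We have $\kappa_3\ll\lambda$.
\end{proposition}

\begin{proof}
The summand in \eqref{eq:third} is symmetric in $x,y,z$. We may thus restrict to
dyadic ranges with $X\le Y\le Z$, counted with multiplicities which are at most
$6$ and independent of $g$. We also fix the greatest common divisors of each of
$g,x,y,z$ with $6$, and write $g_0=(g,6)$. Then $\vartheta(q/gxyz)$ equals
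$w(g)w(x)w(y)w(z)$ times a constant of size $O(P^3)$. After removing this
constant, we have to prove the bound $O(hP^{-2})$.

By Lemma~\ref{le:trilinear} with $H=h/g$, replacing $T$ by $T_0$ causes an error
\[
  \ll P^{-1}\sum_{g\mid q}w(g)\frac hg\ll hP^{-2}.
\]
Since $HT_0(\bfx;xyz/H)=B(H/xy)/z$, it remains to show that
\begin{equation}\label{eq:remaining}
  \sum_{xyz\mid q}\frac{w(xyz)}z\,
  \Bigl|\sum_{g\mid Q}\mu(g)w(g)B\Bigl(\frac h{g_0gxy}\Bigr)\Bigr|\ll hP^{-2},
\end{equation}
where $Q$ is the product of the primes dividing $q$ but not $6xyz$.

Write $B(u)=u-C(u)$ with $C(u)=\lfloor u\rfloor+\{u\}^2$. We have
\[
  0\le\sum_{g\mid Q}\frac{\mu(g)w(g)}g=\prod_{p\mid Q}\Bigl(1-\frac1{p-3}\Bigr)
  \ll P\frac{xyz}{\phi(xyz)} .
\]
So the linear term contributes
$\ll hP\bigl(\sum_{x\mid q}w(x)/\phi(x)\bigr)^3\ll hP^{-2}$ to
\eqref{eq:remaining}.

For the other term, put $S(u)=\sum_{d\ge1}\mu(d)C(u/d)$. Then
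\begin{equation}\label{eq:S}
  S(u)\ll u^2\quad(u\le2),\qquad S(u)\ll u(\log u)^{-2}\quad(u\ge2).
\end{equation}
The first bound is clear. For the second, we have
$S(u)=1+\sum_d\mu(d)\{u/d\}^2$, and the terms with $d\le u/\log^2u$ are bounded
trivially. For the others we use partial summation and the prime number theorem
in the form $\sum_{d\le v}\mu(d)\ll v(\log2v)^{-6}$. This suffices because
$v\mapsto\{u/v\}^2$ has variation $O(\log^2u)$ on $[u/\log^2u,u]$ and equals
$u^2/v^2$ for $v>u$.

The function $g\mapsto\mu(g)w(g)[g\mid Q]$ is the Dirichlet convolution
$\mu*\nu_Q$. Here $\nu_Q$ is the bounded multiplicative function with
$\nu_Q(p^j)=1-w(p)$ for $p\mid Q$ and $\nu_Q(p^j)=1$ otherwise, for $j\ge1$.
Hence
\[
  \sum_{g\mid Q}\mu(g)w(g)C(u/g)=\sum_{n\ge1}\nu_Q(n)S(u/n).
\]
Fix $x$ and $z$, and collect the terms with $yn=m$. Their total weight is
\[
  \sum_{yn=m,\ y\mid q/(xz)}w(y)\,|\nu_Q(n)|\le4w(m)^2 .
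\]
Indeed, this weight factors over the primes $p\mid m$. For $p>3$, the factor is
either $1$ or $2w(p)-1\le w(p)^2$, and for $p\le3$ it is at most $2$.

As $w^2$ has bounded averages, \eqref{eq:S} and dyadic summation give
$\sum_mw(m)^2|S(u/m)|\ll u$ for every $u>0$. Taking $u=h/(g_0x)$, we bound the
contribution of $C$ to \eqref{eq:remaining} by a constant times
\[
  h\sum_{x\mid q}\sum_{z\mid q}\frac{w(x)w(z)}{xz}\ll hP^{-2}.\qedhere
\]
\end{proof}

\subsection{Proofs of the Main Results}

\begin{proof}[Proof of Theorem~\ref{th:cumulants}]
As in \cite{MV}, we separate small and large primes. Let $k\ge2$ and
$y=(2kh)^{2k}$. Write $q=q_1q_2$, where $q_1$ contains the primes up to $y$, and
put $P_i=\phi(q_i)/q_i$. By Mertens' estimate, $P_1\gg1/\log2h$ and
$P_2\asymp\rho$.

Let $F_j(q)\le h^j$ be the $j$th factorial moment of $N$. Distinct elements of
$\{1,\dots,h\}$ are distinct modulo each $p\mid q_2$. So for $j\le k$,
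\[
  F_j(q)=F_j(q_1)\prod_{p\mid q_2}\Bigl(1-\frac jp\Bigr)
  =F_j(q_1)P_2^j\bigl(1+O(1/y)\bigr).
\]
Since $\kappa_{[k]}=\sum_{\pi\in\Pi_L}\mu_\pi\prod_{J\in\pi}F_{|J|}$ and
$h^k/y\ll P_1^k$, it follows that
\begin{equation}\label{eq:thinning}
  \kappa_{[k]}(q)=P_2^k\,\kappa_{[k]}(q_1)+O(P^k).
\end{equation}
By inverting \eqref{eq:stirling}, $\kappa_{[k]}(q_1)$ is a fixed linear
combination of $\kappa_1(q_1),\dots,\kappa_k(q_1)$. For $k=2$ and $k=3$, it is
$O(P_1h)$ by \eqref{eq:variance} and Proposition~\ref{prop:third}. As
$P\le\min(\rho,\lambda)$, \eqref{eq:thinning} gives
$\kappa_{[k]}(q)\ll\rho^{k-1}\lambda$ in these two cases. For $k\ge4$,
Proposition~\ref{prop:higher} and $P_1\gg1/\log2h$ give
$\kappa_{[k]}(q_1)\ll P_1^kh^{k/3+\varepsilon}$, and \eqref{eq:thinning}
completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:moments}]
For $j\ge4$, we have $j/3+1/6\le\lfloor j/2\rfloor$. Theorem~\ref{th:cumulants}
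with $\varepsilon=1/6$ therefore gives
$\kappa_{[j]}\ll P^jh^{\lfloor j/2\rfloor}\le\rho\lambda^{\lfloor j/2\rfloor}$.
The bound $\kappa_{[j]}\ll\rho\lambda^{\lfloor j/2\rfloor}$ also holds for $j=2$
and $j=3$. By \eqref{eq:stirling},
\[
  \kappa_j=\lambda+O\bigl(\rho(\lambda+\lambda^{\lfloor j/2\rfloor})\bigr)
  \qquad(j\ge2).
\]
The $k$th central moment is the sum of $\prod_{J\in\pi}\kappa_{|J|}$ over the
partitions $\pi\in\Pi_L$ without singletons. Each product equals
$\lambda^{|\pi|}+O(\rho(\lambda+\lambda^{\lfloor k/2\rfloor}))$, because
$\sum_{J\in\pi}\lfloor|J|/2\rfloor\le\lfloor k/2\rfloor$. The main terms add up
to $\Po_k(\lambda)$, which proves \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:variance}]
The upper bound follows from $\lambda-\kappa_2=-\kappa_{[2]}$. For the lower
bound, let $r$ be a random divisor of $q$ which contains each $p\mid q$
independently with probability $1/(p-1)$. We have $u-B(u)\ge0$ for all $u>0$ and
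$u-B(u)\ge u/2$ for $u\ge1/2$. So \eqref{eq:variance} gives
\[
  \lambda-\kappa_2\ge\frac\lambda2\,\mathbb P(r\le2h).
\]
Let $c>0$ be a small absolute constant. By Mertens' estimates, $r$ has no prime
factor above $\max(2,h^c)$ with probability $\gg\rho$. Independently of this
event, the product of its odd prime factors up to $h^c$ has expected logarithm
at most $\frac12\log h$. That product is thus at most $h$ with probability at
least $1/2$. Hence $\mathbb P(r\le2h)\gg\rho$. The second assertion of the
proposition follows from the first and Theorem~\ref{th:moments}.
\end{proof}

\end{document}
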